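# One photoacoustic measurement determines the sound speed and the source, for almost every source

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the simultaneous recovery of the sound speed and the initial pressure from one measurement of the acoustic wave, in dimension $n\ge3$. For almost every initial pressure in any given Hölder space, both are uniquely determined and the speed is Hölder stable. This holds for every smooth speed, without geometric assumptions, and for an arbitrarily small open sensor region. As a consequence, for almost every absorption coefficient, the acoustic data from two point illuminations determine the diffusion coefficient, the absorption coefficient and the sound speed. For nontrapping speeds and an enclosing sensor, all three are Hölder stable.

## 1. Introduction

In photoacoustic tomography, absorbed light creates an initial pressure $f$. One records, outside the sample, the solution of
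$$\partial_t^2u=c^2\Delta u\ \text{ in }\mathbb R\times\mathbb R^n,\qquad u(0)=f,\quad \partial_tu(0)=0.\tag{1}$$
Bonnetier, Choulli and Triki [BCT] proved that the initial pressures produced by two point sources of light determine the optical coefficients with Hölder stability. These pressures are not measured directly. They are computed from $u$ on the assumption that the sound speed $c$ is known, which in practice it is not. The underlying question is whether the acoustic data determine $c$ and $f$ together.

### Previous results

If one of $c$, $f$ is known, the other can be recovered under natural hypotheses (Stefanov and Uhlmann [SU1, SU2]). When both are unknown, uniqueness has been proved under structural assumptions:

- radial speeds (Finch and Hickmann [FH]);
- constant speeds and special sources (Liu and Uhlmann [LU]);
- ordered speeds, or harmonic $c^{-2}-\tilde c^{-2}$ (Knox and Moradifam [KM]);
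- monotonicity conditions (Kian and Uhlmann [KU]);
- piecewise constant speeds with inclusions built from balls, with Hölder stability for one ball (Kian and Liu [KL]).

Acosta [Ac] assumes a relation between the uncertainties in the two unknowns. Moradifam [Mo] proves Lipschitz stability when $f$ is a prescribed function of $c$ and there is a convex foliation. Ma and Zhai [MZ] obtain Lipschitz estimates by Carleman inequalities, a method that requires a convexity condition. The general problem is described as open in [KL, Mo]. Its linearization at a smooth pair is unstable in every scale of Sobolev spaces [SU3].

Some related results use different data. Helin, Lassas and Oksanen [HLO] recover the scattering relation from one known, specially designed source. Ilmavirta, Saksala, Tarikere and Uhlmann [ISTU] recover an arbitrary smooth speed from a separate wave for each interior point. Feizmohammadi and Krupchyk [FK] prove generic uniqueness for a potential and initial data on a closed manifold whose metric is known.

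### Setting

Let $n\ge3$ and let $\Omega\subset\mathbb R^n$ be a bounded Lipschitz domain. A *speed* is a positive function $c$ with $c-1\in C_c^\infty(\Omega)$. A family of speeds is *bounded* if $c$, $1/c$ and each derivative of $c$ are uniformly bounded, and the supports of $c-1$ lie in one compact set $K\subset\Omega$. Sources are real functions on $\Omega$, extended by zero.

The *sensor* $S$ is either a nonempty open subset of $\mathbb R^n\setminus\overline\Omega$, or the boundary of a smooth bounded domain $D\supset\overline\Omega$. Let $d_c$ be the distance of the metric $c^{-2}dx^2$. We always assume
$$T>T_c:=\max_{x\in\overline\Omega}d_c(x,S).$$
For $T<T_c$, part of $f$ is invisible even when $c$ is known.

Put $U(t)=\int_0^tu$. For $f\in L^2$ this is continuous in $t$ with values in $H^1$, so it has traces. The discrepancy between the data of two pairs $(c,f)$ and $(\tilde c,\tilde f)$ is
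$$\varepsilon=\|U-\tilde U\|_{L^2((0,T)\times S)}.$$
It vanishes exactly when the measurements agree, and it is at most $T\|u-\tilde u\|_{L^2((0,T)\times S)}$.

For stability of the source we use the usual nontrapping hypothesis:

**(NT)** $S=\partial D$ with $D$ strictly convex, and $T$ exceeds the supremum of the lengths of the geodesics of $c^{-2}dx^2$ in $\overline D$.

Fix an integer $k\ge0$ and $0\le\alpha\le1$. Set $\mathcal X=C^{k,\alpha}(\overline\Omega)$, where $C^{k,0}=C^k$, and $s=k+\alpha$. A Borel set $\mathcal R\subset\mathcal X$ is *prevalent* if there is a random element $w$ of $\mathcal X$, with compactly supported law, such that for every $f\in\mathcal X$ one has $f+w\in\mathcal R$ almost surely. This is the standard meaning of "almost every" in a Banach space [HSY].

### New results

**Theorem 1.** *There are explicit sets $\mathcal R\subset\mathcal G\subset\mathcal X$, with $\mathcal R$ prevalent and $\mathcal G$ a dense $G_\delta$, such that the following holds for every speed $c$, every sensor $S$ and every $T>T_c$.*

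*(a) Let $f\in\mathcal G$. If a speed $\tilde c$ and a source $\tilde f\in\mathcal X$ give $\varepsilon=0$, then $\tilde c=c$ and $\tilde f=f$.*

*(b) Let $f\in\mathcal R$. Let $\tilde c$ range over a bounded family of speeds and $\tilde f$ over a bounded subset of $\mathcal X$. Then, with $C$ independent of $(\tilde c,\tilde f)$,*
$$\|c-\tilde c\|_{L^\infty}\le C\varepsilon^\mu,\qquad \mu=\frac1{260\,n(n+s)}.$$

*(c) If in addition $c$ satisfies (NT), then $\|f-\tilde f\|_{H^{-1}(\mathbb R^n)}\le C\varepsilon^{\mu/12}$.*

Parts (a) and (b) allow trapped rays and conjugate points. The competitor $(\tilde c,\tilde f)$ need not be generic or close to $(c,f)$. The strictly positive sources form an open subset of $\mathcal X$, so almost all of them are covered.

Now take the optical model of [BCT]. Let $\Omega$ be $C^{1,1}$ and let $y_1\ne y_2$ lie outside $\overline\Omega$. Fix $M>1$. Let $\mathcal D$ consist of the pairs $(a,b)$ with $a,b\ge1/M$ and $\|a\|_{C^{1,1}(\mathbb R^n)},\|b\|_{C^{0,1}(\mathbb R^n)}\le M$. Let $G_{a,b}$ be the fundamental solution of $-\operatorname{div}(a\nabla\cdot)+b$. The two initial pressures are $f_i=b\,G_{a,b}(\cdot,y_i)|_\Omega$, and we write $\varepsilon_1,\varepsilon_2$ for the corresponding discrepancies.

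**Theorem 2.** *Take $\mathcal X=C^{0,1}(\overline\Omega)$. Let $c,\tilde c$ be speeds, and let $(a,b),(\tilde a,\tilde b)\in\mathcal D$ agree on $\partial\Omega$.*

*(a) If $b|_{\overline\Omega}\in\mathcal G$ and $\varepsilon_1=\varepsilon_2=0$, then $(a,b,c)=(\tilde a,\tilde b,\tilde c)$ in $\Omega$.*

*(b) If $b|_{\overline\Omega}\in\mathcal R$, $c$ satisfies (NT) and $0<\beta<1$, then*
$$\|a-\tilde a\|_{C^{1,\beta}(\overline\Omega)}+\|b-\tilde b\|_{C^{0,\beta}(\overline\Omega)}+\|c-\tilde c\|_{L^\infty}\le C(\varepsilon_1+\varepsilon_2)^\gamma .$$
*The constants $C,\gamma>0$ are uniform in $(\tilde a,\tilde b)$, and in $\tilde c$ within a bounded family.*

For simple speeds we can also treat competitors with no regularity, and smooth sources. A speed is *simple* on a strictly convex $\overline D$ if any two points are joined by a unique geodesic in $\overline D$, depending smoothly on its endpoints. Let $\phi^t$ be the Hamilton flow of $p(x,\xi)=c(x)|\xi|$.

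**Theorem 3.** *Let $c$ and $\tilde c$ both be simple and satisfy (NT). Then $\varepsilon=0$ implies $(c,f)=(\tilde c,\tilde f)$ in each of the following cases.*

*(a) $f,\tilde f\in L^2(\Omega)$, and every orbit of $\phi^t$ passing over $\Omega$ meets the wave front set $WF(f)$.*

*(b) $f,\tilde f$ lie in the Fréchet space $C^\infty_{\overline\Omega}$ of smooth functions supported in $\overline\Omega$, and $f$ lies in a certain dense $G_\delta$ subset that depends only on $c$.*

**Scope.** Some condition on $f$ is necessary in Theorem 1, as Section 7 shows. We do not decide whether every nonzero source gives uniqueness when $T=\infty$. The set $\mathcal G$ contains no smooth function, so there is no conflict with [SU3]. The exponents are not optimized.

**Idea of the proof.** Equal data force $\tilde f$ to be obtained from $f$, at high frequency, by transport along a canonical transformation $\kappa$. A generic $f$ contains corrugated plane waves in all directions, with nearly the largest amplitude that $\mathcal X$ permits. Unless $\kappa$ maps cotangent fibres to fibres, it focuses one of these waves on a caustic, and then $\tilde f\notin\mathcal X$. So $\kappa$ comes from a map of the base. That map is conformal, and an infinitesimal form of Liouville's theorem, integrated along one ray, shows that it is the identity.

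The loss of $L^\infty$ bounds through focusing is classical (Littman [Li]). Encoding many experiments in one source is an idea of [HLO]. Choosing a constant speed by the sharpness of the image is the autofocus method of [Tr].

## 2. The generic sets

Fix $\chi\in C_c^\infty(\{|y|<1\})$ with $\chi\ge0$ and $\int\chi=1$. For an integer $j\ge2$ put
$$\tau=2^{-j},\qquad r=\tau^{6n},\qquad\lambda=r^{-20},\qquad L=6n+2 .$$
Choose a $\tau$-net $\Theta_j$ of the unit sphere with at most $C\tau^{1-n}$ points. Let $\Psi_j$ be the set of phases
$$\psi(y)=\omega\cdot y+\tau^3\cos(v\cdot y/\tau^2),\qquad\omega\in\Theta_j,\quad v\in\{e_l+e_m:1\le l\le m\le n\}.$$
They satisfy
$$|\nabla\psi-\omega|\le2\tau,\qquad\psi''=-\tau^{-1}\cos(v\cdot y/\tau^2)\,vv^T,\qquad|\partial^\beta\psi|\le C_\beta\tau^{3-2|\beta|}\quad(|\beta|\ge2).\tag2$$
Define
$$I(f;x,\psi,h)=r^{-n}\int f(y)\,\chi\Big(\frac{y-x}r\Big)e^{-\mathrm i\psi(y)/h}\,dy .$$
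Let $\mathcal O_j$ be the set of $f\in\mathcal X$ with the following property. For every $\psi\in\Psi_j$ and every $x\in r\mathbb Z^n$ with $\{|y-x|<r\}\subset\Omega$, there is $h\in\{1/(l\lambda):1\le l\le L\}$ such that
$$|I(f;x,\psi,h)|>\tau^{2n}\lambda^{-s}.\tag3$$
Set
$$\mathcal G=\{f:f\in\mathcal O_j\text{ for infinitely many }j\},\qquad\mathcal R=\{f:f\in\mathcal O_j\text{ for all large }j\}.$$

**Lemma 4.** *$\mathcal R$ is prevalent and $\mathcal G$ is a dense $G_\delta$.*

*Proof.* Each $\mathcal O_j$ is open, so $\mathcal G$ is a $G_\delta$ and $\mathcal R$ is Borel. Take independent variables $\zeta_{j,\psi,l}$, uniform on $[-1,1]$, and put
$$w=\sum_{j\ge2}\tau^n\lambda^{-s}\sum_{\psi\in\Psi_j}\sum_{l=1}^L\zeta_{j,\psi,l}\cos(l\lambda\psi).$$
By (2), $\|\cos(l\lambda\psi)\|_{\mathcal X}\le C\lambda^s$. The $j$th block therefore has norm at most $C2^{-j}$. So the law of $w$ has compact support, and every neighbourhood of $0$ has positive probability.

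Fix $f\in\mathcal X$ and $j,\psi,x$. Condition on all variables except $\zeta=(\zeta_{j,\psi,l})_{l\le L}$. Since $|\nabla\psi|\ge1/2$, one integration by parts gives
$$I\big(\cos(m\lambda\psi);x,\psi,1/(l\lambda)\big)=\tfrac12\delta_{lm}+O\big((\lambda r)^{-1}\big).$$
Hence the vector of real parts of $I(f+w;x,\psi,1/(l\lambda))$, $l\le L$, is a fixed vector plus $\tau^n\lambda^{-s}(\frac12\mathrm{Id}+o(1))\zeta$. For large $j$, the probability that (3) fails for $f+w$ at all $L$ values of $h$ is thus at most $C\tau^{nL}$.

There are at most $C\tau^{-n-6n^2}$ pairs $(\psi,x)$, so $\mathbb P(f+w\notin\mathcal O_j)\le C\tau^n$. By the Borel–Cantelli lemma, $f+w\in\mathcal R$ almost surely. Since $w$ is arbitrarily small with positive probability, $\mathcal R$ and $\mathcal G$ are dense. ∎

## 3. Three phase space estimates

If $S=\partial D$, then $U-\tilde U$ solves the free wave equation outside $D$ with zero Cauchy data. The $L^2$ estimate for the Dirichlet problem [LLT] bounds its norm in $L^2((0,T)\times(\mathbb R^n\setminus\overline D))$ by $C\varepsilon$. Replacing $S$ by $\mathbb R^n\setminus\overline D$ does not change $T_c$. So in Sections 3 and 4 we assume that $S$ is open.

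All constants are uniform over a bounded family of speeds, and $O(h^\infty)$ means $O(h^m)$ for every $m$. We write $\pi(x,\xi)=x$, and $N_\delta E$ for the $\delta$-neighbourhood of $E$. For $z=(x,\xi)$ and $0<h<1$, define
$$\varphi_z(y)=(\pi h)^{-n/4}e^{\mathrm i\xi\cdot(y-x)/h-|y-x|^2/2h},\qquad\mathcal Tg(z)=(2\pi h)^{-n/2}\langle g,\varphi_z\rangle,$$
and put $m_h(g;E)=\|\mathcal Tg\|_{L^2(E)}$. Plancherel's theorem gives
$$\int|\mathcal Tg(x,\xi)|^2d\xi=(\pi h)^{-n/2}\int|g(y)|^2e^{-|y-x|^2/h}dy.\tag4$$
In particular, $\mathcal T:L^2(\mathbb R^n)\to L^2(\mathbb R^{2n})$ is an isometry.

The first estimate says that the high frequencies of a Hölder function cannot concentrate in space.

**Lemma 5.** *Let $\Gamma$ be a measurable subset of a fixed compact subset of $\Omega$, and fix $R>1$. For $g\in\mathcal X$,*
$$m_h\big(g;\Gamma\times\{1/R\le|\xi|\le R\}\big)\le Ch^s|\Gamma|^{1/2}\|g\|_{\mathcal X}.$$

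*Proof.* It suffices to bound the $L^2$ norm in $\xi$ by $Ch^s\|g\|_{\mathcal X}$ for each $x\in\Gamma$. By (4), cutting $g$ off smoothly near $\partial\Omega$ causes an exponentially small error. Take $\vartheta\in C_c^\infty(\{|\xi|<1/(2R)\})$ equal to $1$ near $0$. Taylor's formula gives $\|g-\vartheta(hD)g\|_\infty\le Ch^s\|g\|_{\mathcal X}$, and (4) handles this part. The contribution of $\vartheta(hD)g$ is exponentially small, because the Fourier transform of $\varphi_z$ is a Gaussian of width $h^{-1/2}$ centred at $\xi/h$. ∎

The second estimate turns (3) into a lower bound in phase space.

**Lemma 6.** *Let $\psi,x,h$ be as in (3), with $j$ large, and put*
$$E=\{(y,\xi):|y-x|\le2r,\ |\xi-\nabla\psi(y)|\le r^2\}.\tag5$$
*If $q$ is smooth on $\{|y-x|\le r\}$ and $|\partial^\beta q|\le C_\beta h^{-7|\beta|/8}$ for all $\beta$, then*
$$|I(qg;x,\psi,h)|\le Cr^{-n/2}m_h(g;E)+O(h^\infty)\|g\|_2 .$$

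*Proof.* We have $I=\langle\mathcal Tg,\mathcal Tg_0\rangle$, where $g_0=r^{-n}\chi((\cdot-x)/r)\,\bar q\,e^{\mathrm i\psi/h}$ and $\|g_0\|_2\le Cr^{-n/2}$. It remains to show that $\mathcal Tg_0(y_0,\xi)$ is $O(h^\infty)$ in $L^2(E^c)$. Recall that $h\le r^{20}$.

By (4), the region $|y_0-x|>2r$ is negligible. For the same reason, in the remaining region we may smoothly restrict the integral defining $\mathcal Tg_0$ to $|y-y_0|\le h^{1/4}$. There $|\nabla\psi(y)-\nabla\psi(y_0)|\le C\tau^{-1}r^5\le r^2/2$. Outside $E$ it follows that
$$|\xi-\nabla\psi(y)|\ge\tfrac12|\xi-\nabla\psi(y_0)|\ge\tfrac12r^2 .$$
Integrate by parts using the phase $\psi(y)-\xi\cdot y$. By (2), each derivative of the amplitude or of the coefficients costs at most a factor $Ch^{-7/8}$. So each integration gains $Ch^{1/8}|\xi-\nabla\psi(y_0)|^{-1}\le Ch^{1/40}$. Repeating it gives both $O(h^\infty)$ and integrability in $\xi$. ∎

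The third estimate is the only place where the data enter the recovery of the speed. Put
$$F=f/c,\qquad\tilde F=\tilde f/\tilde c,\qquad\kappa_t=\tilde\phi^{-t}\circ\phi^t .$$

**Lemma 7.** *Fix $T'<T$ and compact sets $S_1\subset S$ and $\mathcal Z\subset\mathbb R^n\times(\mathbb R^n\setminus0)$. Suppose that $|t|\le T'$, that $E\subset\mathcal Z$ is measurable and that $\pi\phi^tE\subset S_1$. Then, for $f,\tilde f\in L^2(\Omega)$,*
$$m_h(F;E)\le m_h\big(\tilde F;N_{Ch^{1/4}}\kappa_tE\big)+Ch^{-n}\varepsilon+O(h^\infty)\big(\|f\|_2+\|\tilde f\|_2\big).$$

*Proof.* We may assume that $h$ is small. The operator $H=-c\Delta c$ is self-adjoint and nonnegative on $L^2(\mathbb R^n)$. With $P=\sqrt H$ we have $u/c=\cos(tP)F$. Take $\theta\in C_c^\infty((0,\infty))$ equal to $1$ on a sufficiently large compact interval. For $z$ in a fixed compact subset of $\{\xi\neq0\}$,
$$\|(1-\theta(hP))\varphi_z\|_2=O(h^\infty),\qquad m_h\big(e^{-\mathrm itP}\varphi_z;\{|z'-\phi^tz|\ge h^{1/4}\}\big)=O(h^\infty).\tag6$$

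These are standard facts on coherent states (see [CR]). We recall the proof to show that they are uniform in $c$. The first follows from the semiclassical functional calculus [DS, Ch. 8]. It allows us to replace $hP$ in the second by $Q=hP\,\theta_1(hP)$, where $\theta_1\in C_c^\infty((0,\infty))$ equals $1$ on $\operatorname{supp}\theta$. The Weyl symbol of $Q$ is real, is bounded with all derivatives, and equals $p\,\theta_1(p)+O(h)$. Its Hamilton trajectory from $z$ is $z(t)=\phi^tz+O(h)$.

Let $J_1,\dots,J_{2n}$ be the components of $h^{-1/2}((y,hD_y)-z(t))$. Taylor's formula gives
$$[\partial_t+\mathrm iQ/h,J_i]=\sum_lR_{il}J_l+R_i,$$
where the operators $R$ have symbols bounded with all derivatives. Commutators $[J_i,R]$ are of the same kind. Induction and Gronwall's inequality give $\|J_{i_1}\cdots J_{i_m}e^{-\mathrm itQ/h}\varphi_z\|_2\le C_m$. These norms bound all moments of $h^{-1/2}|z'-z(t)|$ against $|\mathcal Te^{-\mathrm itQ/h}\varphi_z|^2$. This proves (6).

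Now let $E'=N_{h^{1/4}}\phi^tE$. For $g\in L^2$, write $g=\mathcal T^*1_{E'}\mathcal Tg+\mathcal T^*1_{(E')^c}\mathcal Tg$. The first term has norm at most $m_h(g;E')$. By (6), the second pairs to $O(h^\infty)\|g\|_2$ with $e^{-\mathrm itP}\varphi_z$ for every $z\in E$. Taking $g=e^{-\mathrm itP}F$ gives
$$m_h(F;E)\le m_h(e^{-\mathrm itP}F;E')+O(h^\infty)\|f\|_2.\tag7$$
The same argument for $\tilde c$, backwards in time, gives
$$m_h(e^{-\mathrm it\tilde P}\tilde F;E')\le m_h\big(\tilde F;N_{Ch^{1/4}}\kappa_tE\big)+O(h^\infty)\|\tilde f\|_2.\tag8$$

To join these estimates, let $k_h=h^{-1}k_1(\cdot/h)$ be the Schwartz function with Fourier transform $2\theta(h\,\cdot)$. Since $\theta$ vanishes on the negative axis,
$$\theta(hP)e^{-\mathrm itP}F=\int k_h(t')\,\frac{u(t+t')}c\,dt'=-\int k_h'(t')\,\frac{U(t+t')}c\,dt'.$$
Subtract the same formula for $(\tilde c,\tilde f)$ and pair with $\varphi_z$, $z\in E'$. The regions $|t+t'|\ge T$ and $y\notin S$ are negligible, since $\|U(t)\|_2\le C|t|\|f\|_2$. On $S$ both speeds equal $1$, and $U-\tilde U$ is odd in $t$. Using $\|k_h'\|_2\le Ch^{-3/2}$ and (6), we get
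$$|\langle e^{-\mathrm itP}F-e^{-\mathrm it\tilde P}\tilde F,\varphi_z\rangle|\le Ch^{-3/2}\varepsilon+O(h^\infty)\big(\|f\|_2+\|\tilde f\|_2\big).$$
As $E'$ is bounded and $(n+3)/2\le n$, this together with (7) and (8) proves the lemma. ∎

## 4. Recovery of the speed

The main estimate uses the source at a single scale. In particular, it also applies to smooth sources in $\mathcal O_j$.

**Proposition 8.** *Fix $c$, a bounded family of speeds containing it, and $M>0$. Let $N=130\,n(n+s)$. Suppose that $\tilde c$ is in the family and that*
$$\|f\|_{\mathcal X},\|\tilde f\|_{\mathcal X}\le M,\qquad f\in\mathcal O_j,\qquad\varepsilon\le\tau^N .$$
*Then $\|c-\tilde c\|_\infty\le C\tau^{1/2}$, with $C$ independent of $j,f,\tilde f,\tilde c$.*

*When $\mathcal X=C^{0,1}(\overline\Omega)$, the hypothesis $f\in\mathcal O_j$ may be replaced by $qf\in\mathcal O_j$ for some $q$ with $\|q\|_{C^2(\overline\Omega)}\le M$.*

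*Proof.* We may assume that $\tau$ is small. By compactness and the Hopf–Rinow theorem, there are $T'<T$ and a finite set $S_0\subset S$ such that every point of $K$ is joined to $S_0$ by a $c$-geodesic of length at most $T'$. Put
$$\mathcal E(x)=\sum_{|\beta|\le3}|\partial^\beta(c-\tilde c)(x)| .$$

Let $0\le t\le T'$ and $\rho_*=(x_*,\xi_*)$ satisfy $x_*\in K$ and $\pi\phi^t\rho_*\in S_0$. Write
$$\kappa_t=(X,\Xi),\qquad V(x)=X(x,\xi_*)-x,\qquad Z=\sum_{|\beta|\le2}|\partial^\beta V(x_*)| .$$
Steps 1–3 prove the pointwise estimate
$$\mathcal E(x_*)\le C(Z+\tau^{1/2}).\tag9$$
Since $\mathcal E$ is bounded, we may assume that $Z$ is below a small fixed constant. Since $X$ is homogeneous of degree $0$ in $\xi$, we may assume $|\xi_*|=1$.

Put $A=\partial_xX$ and $B=\partial_\xi X$. All derivatives of the flows are uniformly bounded on compact subsets of $\{\xi\ne0\}$. Hence there is a ball $\mathcal N$ of fixed radius about $\rho_*$ on which:

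- $|A-\mathrm{Id}|\le1/2$;
- $x$ and $X$ stay in a fixed compact subset of $\Omega$;
- $\pi\phi^t$ stays in a fixed compact subset of $S$.

**Step 1: there are no caustics.** Let $\psi\in\Psi_j$ and $Y(y)=X(y,\nabla\psi(y))$. We claim that $\det Y'(y_0)\ne0$ whenever $(y_0,\nabla\psi(y_0))$ lies in the concentric ball $\frac12\mathcal N$.

Suppose not. Choose $x\in r\mathbb Z^n$ with $|x-y_0|\le\sqrt n\,r$. Take $h$ from (3), and let $E\subset\mathcal N$ be the set (5). Lemma 6, applied to $f=cF$, gives
$$\tau^{2n}\lambda^{-s}\le Cr^{-n/2}m_h(F;E).\tag{10}$$
Under the alternative hypothesis, first mollify $q$ at scale $h^{7/8}$ with an even kernel. This changes $I(qf;x,\psi,h)$ by $O(h^{7/4})=o(\tau^{2n}\lambda^{-1})$. Lemma 6 applies to $c$ times the mollified function, so (10) holds again. This is the only use of the hypothesis involving $\mathcal O_j$.

By (2), $|Y'|\le C\tau^{-1}$ and $|Y''|\le C\tau^{-3}$. So on $E$,
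$$X(y,\xi)=Y(y_0)+Y'(y_0)(y-y_0)+O(\tau^{-3}r^2).$$
The matrix $Y'(y_0)$ is singular, and $h^{1/4}\le r^2$. Therefore $\Gamma=\pi N_{Ch^{1/4}}\kappa_tE$ lies in a box with $n-1$ sides of length $Cr/\tau$ and one side of length $C\tau^{-3}r^2$. Thus $|\Gamma|\le C\tau^{-n-2}r^{n+1}$. Lemmas 7 and 5 give
$$r^{-n/2}m_h(F;E)\le C(r\tau^{-n-2})^{1/2}\lambda^{-s}+Cr^{-n/2}\lambda^n\tau^N+O(h^\infty)\le C\big(\tau^{5n/2-1}+\tau^{7n^2}\big)\lambda^{-s}.$$
Since $5n/2-1\ge2n+\frac12$, this contradicts (10) for small $\tau$.

**Step 2: $\kappa_t$ nearly preserves fibres.** Take $(x_1,\xi_1)\in\frac14\mathcal N$ with $|\xi_1|=1$. Choose $\omega\in\Theta_j$ within $\tau$ of $\xi_1$, and any $v=e_l+e_m$. For the corresponding phase, $Y'=A+B\psi''$. So (2) gives
$$\det Y'(y)=\det A\cdot\Big(1-\tau^{-1}\cos(v\cdot y/\tau^2)\;v^TA^{-1}Bv\Big),$$
where $A$ and $B$ are evaluated at $(y,\nabla\psi(y))$.

On the ball $|y-x_1|\le\tau$, the number $v^TA^{-1}Bv$ differs by $O(\tau)$ from its value at $(x_1,\xi_1)$, while the cosine takes both values $\pm1$. By Step 1 the determinant does not change sign. Therefore
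$$|v^TA^{-1}Bv|\le C\tau\quad\text{at }(x_1,\xi_1).$$
Because $\kappa_t$ is symplectic, $AB^T=BA^T$, so $A^{-1}B$ is symmetric. Polarization gives $|B|\le C\tau$. By homogeneity this holds on a fixed ball about $\rho_*$. Interpolating with the uniform bounds on higher derivatives, we obtain
$$|\partial^\beta_{x,\xi}B(\rho_*)|\le C_\beta\tau^{1/2}\quad\text{for all }\beta.\tag{11}$$

**Step 3: conformal rigidity.** Both flows preserve the form $\xi\cdot dx$, so $A^T\Xi=\xi$. Both conserve their Hamiltonians, and $p=\tilde p$ over $S$. Hence $\tilde p\circ\kappa_t=p$ on $\mathcal N$. This says that
$$\xi^TR\,\xi=0,\qquad\text{where }R=\tilde c(X)^2(A^TA)^{-1}-c(x)^2\,\mathrm{Id}.$$
By (11), any derivative of the symmetric matrix $R$ that includes a $\xi$-derivative is $O(\tau^{1/2})$ at $\rho_*$. Applying $\partial_x^\beta\partial_{\xi_l}\partial_{\xi_m}$ to $\xi^TR\xi=0$ therefore gives
$$\partial_x^\beta R(\rho_*)=O(\tau^{1/2})\quad\text{for all }\beta.\tag{12}$$

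Now fix $\xi=\xi_*$, so that $A=\mathrm{Id}+V'$. Put
$$\sigma=\tfrac1n\operatorname{div}V,\qquad\Sigma=V'+V'^T-2\sigma\,\mathrm{Id}.$$
We have $A^TA=c^{-2}\tilde c(X)^2\,\mathrm{Id}-c^{-2}A^TAR$. Hence $\Sigma$ is the trace-free part of $-V'^TV'-c^{-2}A^TAR$. Each derivative of $V'^TV'$ of order at most $3$ is a sum of products, in each of which one factor is a first or second derivative of $V$ and the other is bounded. So
$$|\partial^\beta\Sigma(x_*)|\le C(Z+\tau^{1/2}),\qquad|\beta|\le3 .$$

With summation over repeated indices and $\hat\Sigma=\Sigma+2\sigma\,\mathrm{Id}$, direct computation gives
$$2(n-1)\Delta\sigma=\partial_i\partial_l\Sigma_{il},$$
$$2(n-2)\partial_i\partial_l\sigma=\partial_i\partial_m\Sigma_{ml}+\partial_l\partial_m\Sigma_{mi}-\Delta\Sigma_{il}-2\delta_{il}\Delta\sigma,$$
$$2\partial_i\partial_lV_m=\partial_i\hat\Sigma_{lm}+\partial_l\hat\Sigma_{im}-\partial_m\hat\Sigma_{il}.$$
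These are the classical identities behind Liouville's theorem. Since $n\ge3$, they express each third derivative of $V$ as a constant linear combination of second derivatives of $\Sigma$. Consequently
$$|\partial^\beta V(x_*)|\le C(Z+\tau^{1/2}),\qquad|\beta|\le4.\tag{13}$$

Finally,
$$(c^2-\tilde c^2)\,\mathrm{Id}=\big[\tilde c(x+V)^2(A^TA)^{-1}-\tilde c(x)^2\,\mathrm{Id}\big]-R .$$
The bracket is a smooth function of $(x,V,V')$ that vanishes when $V=0$ and $V'=0$. Differentiate up to three times and use (12) and (13). Since $c+\tilde c$ is bounded below, (9) follows.

**Step 4: integration along a ray.** Let $x\in K$. Choose a unit speed geodesic of length $t_0\le T'$ from $x$ to $S_0$, with final covector $\rho_0$. Put $\rho_t=\phi^{-t}\rho_0$ and $x_t=\pi\rho_t$, so that $x_{t_0}=x$. Define
$$W(t)=\sum_{|\beta|\le2}\big|\partial^\beta(\tilde\phi^{-t}-\phi^{-t})(\rho_0)\big| .$$
Subtract the two Hamilton systems and differentiate up to twice in the initial point. Two derivatives of the difference of the Hamilton vector fields involve at most three derivatives of $c-\tilde c$. Hence
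$$W(t)\le C\int_0^t\big(W(t')+\mathcal E(x_{t'})\big)\,dt'.$$
Since $\kappa_t-\mathrm{id}=(\tilde\phi^{-t}-\phi^{-t})\circ\phi^t$, the quantity $Z$ at $\rho_*=\rho_t$ is at most $CW(t)$. So (9) gives $\mathcal E(x_t)\le C(W(t)+\tau^{1/2})$ when $x_t\in K$. When $x_t\notin K$, we have $\mathcal E(x_t)=0$. Gronwall's inequality yields $W\le C\tau^{1/2}$ on $[0,t_0]$, and hence $\mathcal E(x)\le C\tau^{1/2}$. ∎

## 5. Proofs of Theorems 1 and 2

We use two results for a known speed.

*Unique continuation* (Tataru [Ta]; see [SU1]). A finite energy solution that vanishes on $(-T,T)\times S$, with $S$ open, vanishes where $|t|+d_c(x,S)<T$.

*Observability* ([SU1, Theorems 1 and 3]). Assume (NT). If $g\in H^1$ is supported in a fixed compact subset of $D$, and $u_g$ solves (1) with source $g$, then
$$\|g\|_{H^1}\le C\|u_g\|_{H^1((0,T)\times\partial D)}.\tag{14}$$

**Proof of Theorem 1.** (a) Proposition 8 applies for infinitely many $j$, so $c=\tilde c$. Then $U-\tilde U$ is an odd solution that vanishes on the sensor, which we may take to be open. By unique continuation it vanishes near $\{0\}\times\overline\Omega$. Its time derivative at $t=0$ is $f-\tilde f$.

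(b) Suppose $f\in\mathcal O_j$ for all $j\ge j_0$. If $0<\varepsilon\le2^{-j_0N}$, apply Proposition 8 with the largest $j$ such that $\varepsilon\le2^{-jN}$. This gives $\|c-\tilde c\|_\infty\le C\varepsilon^{1/(2N)}$. For larger $\varepsilon$ the estimate follows from the a priori bounds.

(c) Let $U^\circ$ be the integrated wave of the pair $(c,\tilde f)$. The function $z=\int_0^t(U^\circ-\tilde U)$ has zero Cauchy data and satisfies
$$c^{-2}\partial_t^2z-\Delta z=(c^{-2}-\tilde c^{-2})(\tilde f-\tilde u).$$
The energy estimate gives $\|(U^\circ-\tilde U)(t)\|_2\le C\|c-\tilde c\|_\infty$ for $|t|\le T$. Also, $U^\circ-\tilde U$ is bounded in $H^1$. The trace inequality and (b) give
$$\varepsilon':=\|U-U^\circ\|_{L^2((0,T)\times\partial D)}\le\varepsilon+C\|c-\tilde c\|_\infty^{1/2}\le C\varepsilon^{\mu/2}.$$

Put $g=f-\tilde f$, so that $u_g=\partial_t(U-U^\circ)$. Convolve $u_g$ in time with an even mollifier supported in $(-\eta,\eta)$. The result is $u_{g_\eta}$ for a smooth $g_\eta$. For small $\eta$, finite propagation speed keeps the support of $g_\eta$ in a fixed compact subset of $D$. Since $\partial_tu_g$ is bounded in $H^{-1}$, we have $\|g-g_\eta\|_{H^{-1}}\le C\eta$.

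Fix $T'<T$ for which (NT) still holds. On $(0,T')\times\partial D$, the function $u_{g_\eta}$ has $L^2$ norm at most $C\varepsilon'/\eta$ and $H^2$ norm at most $C\eta^{-3}$. Interpolation and (14) give
$$\|g\|_{H^{-1}}\le C\big(\eta+(\varepsilon')^{1/2}\eta^{-2}\big).$$
Take $\eta=(\varepsilon')^{1/6}$ when $\varepsilon'$ is small. Otherwise use the a priori bound. ∎

**Proof of Theorem 2.** We use two results of [BCT]. First, uniformly on $\mathcal D$, the functions $G_{a,b}(\cdot,y_i)$ are bounded in $C^2(\overline\Omega)$ and bounded below there by a positive constant (Theorem 2.2 and Proposition 2.1 of [BCT]). Second, for pairs in $\mathcal D$ that agree on $\partial\Omega$, Theorem 1.1 of [BCT] gives
$$\|a-\tilde a\|_{C^{1,\beta}(\overline\Omega)}+\|b-\tilde b\|_{C^{0,\beta}(\overline\Omega)}\le C\Big(\sum_{i=1}^2\|f_i-\tilde f_i\|_{C(\overline\Omega)}\Big)^{\gamma_0}\tag{15}$$
for some $\gamma_0>0$.

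By the first result, all the initial pressures are bounded in $\mathcal X$, and $b=qf_1$ with $q=1/G_{a,b}(\cdot,y_1)$ bounded in $C^2(\overline\Omega)$. So the last statement of Proposition 8 applies to $f_1$.

In case (a), it gives $c=\tilde c$. Unique continuation then gives $f_i=\tilde f_i$ for $i=1,2$, and (15) finishes the proof.

In case (b), it gives $\|c-\tilde c\|_\infty\le C\varepsilon_1^\mu$. The proof of Theorem 1(c) uses genericity only through this bound. Hence $\|f_i-\tilde f_i\|_{H^{-1}}\le C(\varepsilon_1+\varepsilon_2)^{\mu/12}$ for $i=1,2$.

Let $\delta=\|f_i-\tilde f_i\|_{C(\overline\Omega)}$. By the Lipschitz bound and the interior cone property, $f_i-\tilde f_i$ has constant sign and size at least $\delta/2$ on a ball in $\Omega$ of radius $\delta/C$. Testing against a bump on that ball gives $\delta^{n/2+2}\le C\|f_i-\tilde f_i\|_{H^{-1}}$. Now apply (15). ∎

## 6. Proof of Theorem 3

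By unique continuation it suffices to show that $c=\tilde c$. Suppose not. Simple metrics in one conformal class are determined by their boundary distances (Mukhometov and Romanov [MR]; see also [Cr]). So $|d_{\tilde c}-d_c|$ has a positive maximum on $\partial D\times\partial D$, at a point $(x,y)$ with $x\ne y$. Put
$$d=d_c(x,y),\qquad\delta=d_{\tilde c}(x,y)-d\ne0 .$$

At $(x,y)$ the two distance functions have the same tangential derivatives. Hence the two geodesics from $x$ to $y$ have the same initial covector and the same final covector. Let $\gamma,\tilde\gamma$ be the corresponding complete unit speed orbits, starting over $x$. Then
$$\gamma(t)=\tilde\gamma(t)\quad(t\le0),\qquad\gamma(t)=\tilde\gamma(t+\delta)\quad(t\ge d).$$
The orbit $\gamma$ passes over $\Omega$. Otherwise it would be an orbit of both flows, and $\delta$ would vanish.

Choose $T'<T$ larger than $d$ and $d+\delta$, and let $0<\ell<d$. The point $\gamma(\ell+T')$ lies over the exterior of $\overline D$, and $\kappa_{T'}\gamma(\ell)=\tilde\gamma(\ell+\delta)$. The point $\tilde\gamma(\ell+\delta-T')$ also lies over the exterior, and $\phi^{T'}\tilde\phi^{-T'}\tilde\gamma(\ell+\delta)=\gamma(\ell+\delta)$.

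Apply Lemma 7 with $t=T'$. Then apply it with $t=-T'$ and the two pairs exchanged. We find that for every neighbourhood $E'$ of $\gamma(\ell+\delta)$ there is a neighbourhood $E$ of $\gamma(\ell)$ such that
$$m_h(F;E)\le m_h(F;E')+O(h^\infty)\big(\|f\|_2+\|\tilde f\|_2\big).\tag{16}$$
This holds uniformly over all pairs of sources with equal data.

**Case (a).** A point lies outside $WF(f)=WF(F)$ exactly when $m_h(F;E)=O(h^\infty)$ for some neighbourhood $E$ of it [Fo, §3.2]. (The local $L^2$ and supremum versions of this criterion are equivalent, by the reproducing formula for $\mathcal T$.) So (16) shows that $\gamma(\ell)\in WF(f)$ implies $\gamma(\ell+\delta)\in WF(f)$. The set of such $\ell$ is nonempty by hypothesis and is contained in $(0,d)$. This is impossible, since $\delta\neq0$.

**Case (b).** Let $\rho=(x_0,\xi_0)$ range over a countable dense subset of $\Omega\times(\mathbb R^n\setminus0)$, and let $j\ge1$. Let $\mathcal U_{\rho,j}$ be the set of $f\in C^\infty_{\overline\Omega}$ for which there are an integer $m\ge1$ and $h<1/j$ such that $g=H^m(f/c)$ satisfies
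$$m_h(g;\{|z-\rho|<1/j\})>\tfrac12\|g\|_2,\qquad m_h(g;\{|x-x_0|\ge1/j\})<\tfrac14\|g\|_2,\qquad\|g\|_{H^2}<h^{-3}\|g\|_2 .$$

This set is open. To see that it is dense, take a nonzero real $\chi_0\in C_c^\infty(\Omega\cap\{|x-x_0|<1/(2j)\})$ and put
$$f_h=f+h^mc\,\chi_0\cos(x\cdot\xi_0/h).$$
Then $f_h\to f$ in $C^{m-1}$ as $h\to0$, and in $L^2$
$$h^mH^m(f_h/c)=p(x,\xi_0)^{2m}\chi_0\cos(x\cdot\xi_0/h)+O(h).$$
Half of the squared norm of the right side concentrates at frequency $\xi_0$, and all of it concentrates over $\operatorname{supp}\chi_0$. The $H^2$ norm of the left side is $O(h^{-2})$. So $f_h\in\mathcal U_{\rho,j}$ for small $h$. Since $m$ is arbitrary, $\mathcal U_{\rho,j}$ is dense. The dense $G_\delta$ in the theorem is $\bigcap_{\rho,j}\mathcal U_{\rho,j}$.

Let $f$ belong to it. Differentiating the data $2m$ times in $t$ shows that the sources $cg=(-c^2\Delta)^mf$ and $(-\tilde c^2\Delta)^m\tilde f$ also give equal data. By (14) for $\tilde c$ and the trace theorem, the second has $L^2$ norm at most $C\|g\|_{H^2}$, with $C$ independent of $m$.

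Choose $\ell$ with $\pi\gamma(\ell)\in\Omega$. By simplicity, $\pi\gamma(\ell+\delta)\ne\pi\gamma(\ell)$. Choose $E'$ whose projection is at positive distance from $\pi\gamma(\ell)$, and let $E$ be as in (16). For $\rho$ close to $\gamma(\ell)$ and $j$ large, (16) applied to the differentiated sources gives $\frac12\le\frac14+O(h^\infty)$ with $h<1/j$. This is a contradiction. ∎

**Remark.** Case (a) covers the standard random models. Let $f=f_0+w|_\Omega$, where $f_0\in L^2(\Omega)$ and $w$ is a stationary Gaussian field whose spectral density is integrable and bounded below by a multiple of $\langle\xi\rangle^{-m}$. Matérn fields are examples. For nonzero $\chi_0\in C_c^\infty(\Omega)$ and $|\omega|=1$, the Gaussian variable $\widehat{\chi_0f}(l\omega)$ has variance at least $l^{-m}/C$. Almost surely, therefore, it does not decay rapidly as $l\to\infty$. Using countably many $\chi_0$ and $\omega$, we see that $WF(f)$ almost surely contains every nonzero covector over $\Omega$.

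## 7. Exceptional sources exist

Let $\Omega$ be the unit ball, let $c=1$, and let $f\in C_c^\infty(\Omega)$ be radial. Given any finite $T$, choose a radial speed $\tilde c\ne1$ with $\int_{1/2}^1d\varrho/\tilde c(\varrho)>T$.

The radial wave equation is also hyperbolic with the radius as the evolution variable. So $u|_{\{|x|\ge1\}}$ extends to a smooth radial solution with speed $\tilde c$ on $\{x\ne0\}$, even in $t$. Cut off its value at $t=0$ inside $\{|x|<1/2\}$ to obtain a smooth source $\tilde f$. By finite propagation speed, $\tilde u=u$ outside $\Omega$ for $|t|<T$.

Thus the conclusion of Theorem 1(a) fails for this $f$, for every finite $T$ and every sensor. The set $\mathcal G$ cannot be replaced by the set of all nonzero sources, or of all nonzero nonnegative ones.
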